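\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\fd{\mathfrak{d}}
\newcommand{\Th}{\|\Theta\|}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Hyperelliptic extensions of the beta integral]
{On the beta integral and the Frenkel--Turaev summation.
Hyperelliptic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 33E20; Secondary 14H42, 33D67, 33E05}
\keywords{Elliptic beta integral, Frenkel--Turaev summation,
hyperelliptic curves, Riemann theta functions}

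\begin{abstract}
Hypergeometric identities, such as the one by Chaundy and Bullard, come in
ordinary, basic and elliptic versions. We show that the two fundamental
identities of the elliptic level extend to hyperelliptic curves of every
genus $g$. The main result evaluates an $n$-fold integral with $2g+2n+2$
parameters as a product of gamma functions attached to the curve and two
Riemann theta functions. For $g=1$ it gives Spiridonov's elliptic beta
integral and its multiple version of type $C_n$. The nome and the base
become deck transformations of an infinite cyclic covering of the curve.
We also obtain a terminating summation with $2g+2$ balanced parameters
whose case $g=1$ is the Frenkel--Turaev summation.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The Chaundy--Bullard identity
\[
1=(1-x)^{n+1}\sum_{k=0}^m\binom{n+k}{k}x^k
+x^{m+1}\sum_{k=0}^n\binom{m+k}{k}(1-x)^k
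\]
is Euler's beta integral, normalized to $1$ and cut in two at $x$; see
\cite{KS08}. Hoshi, Katori, Koornwinder and Schlosser \cite{HKKS} lifted it
to the basic and the elliptic level. Their lattice path model rests on the
addition formula for
$\theta(x;p)=\prod_{k\ge0}(1-p^kx)(1-p^{k+1}/x)$, and it led them back to
the Frenkel--Turaev summation \cite{FT97}. With
$(x)_k=\prod_{j=0}^{k-1}\theta(xq^j;p)$ and $bcde=a^2q^{n+1}$, this reads
\begin{multline}\label{FT}
\sum_{k=0}^n\frac{\theta(aq^{2k};p)}{\theta(a;p)}
\frac{(a,b,c,d,e,q^{-n})_k}{(q,aq/b,aq/c,aq/d,aq/e,aq^{n+1})_k}\,q^k\\
=\frac{(aq,aq/bc,aq/bd,aq/cd)_n}{(aq/b,aq/c,aq/d,aq/bcd)_n}.
\end{multline}
It is the terminating form of Spiridonov's elliptic beta integral
\cite{Sp01}, which is the case $n=1$ of
\begin{multline}\label{ellbeta}
\frac{(p;p)_\infty^n(q;q)_\infty^n}{(4\pi i)^n\,n!}\oint
\prod_{i<j}\frac1{\Gamma_{p,q}(x_i^{\pm1}x_j^{\pm1})}
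\prod_{i=1}^n\frac{\prod_{j=1}^{2n+4}\Gamma_{p,q}(a_jx_i^{\pm1})}
{\Gamma_{p,q}(x_i^{\pm2})}\frac{dx_i}{x_i}\\
=\prod_{i<j}\Gamma_{p,q}(a_ia_j).
\end{multline}
Here $\Gamma_{p,q}(x)=\prod_{k,l\ge0}(1-p^{k+1}q^{l+1}/x)/(1-p^kq^lx)$ is
Ruijsenaars' elliptic gamma function \cite{Ru97}, $\pm$ indicates a product
over all signs, $|a_j|<1=|x_i|$, and $\prod a_j=pq$. The multiple integral
was proposed by van Diejen and Spiridonov \cite{DS01} and proved by Rains
\cite{Ra10}; see also \cite{Sp07}.

It is natural to ask whether the sequence ``ordinary, basic, elliptic''
continues. Spiridonov \cite{SpS} lists the passage to Riemann surfaces of
higher genus among the open problems of the subject. In \cite{Sp06} he
found a summation of arbitrary genus, which is a telescoping sum. To our
knowledge neither \eqref{FT} nor \eqref{ellbeta} has been extended. The
evident obstacle is that a curve of genus $g\ge2$ has no translations that
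could serve as the base $q$.

The purpose of this paper is to present \textit{hyperelliptic extensions of
\eqref{FT} and \eqref{ellbeta}}. We first introduce the objects that enter.

Let $H$ be the smooth curve $v^2=R(u)$ of genus $g\ge1$, where
$\deg R=2g+2$. Let $\iota$ be the involution $v\mapsto-v$, and let $\infty$
be the polar divisor of $u$. Fix a connected unramified covering $X\to H$
with infinite cyclic deck group $\langle\sigma\rangle$. (Cut $H$ along a
non-separating loop and glue copies in a row.) Fix a lift $s$ of $\iota$.
Then $s^2=1$ and $s\sigma s=\sigma^{-1}$. There is a unique real harmonic
function $U$ on $X$ with $U\circ\sigma=U+1$ and $U\circ s=-U$. As
\textit{nome} and \textit{base} we take the automorphisms
\[
p:=\sigma^\alpha,\qquad q:=\sigma^\beta,
\]
where $\alpha,\beta$ are coprime odd positive integers.

The role of $|1-x/y|$ is played by a function $e(x,y)\ge0$ on $X\times X$,
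constructed in Lemma~\ref{lem:e}, with the following properties. Throughout,
$z$ denotes a local coordinate.
\begin{itemize}
\item[(a)] $\log e$ is smooth and harmonic in each variable for $x\ne y$,
and $\log e(x,y)-\log|z(x)-z(y)|$ is smooth near the diagonal.
\item[(b)] $e(\sigma x,\sigma y)=e(sy,sx)=e(x,y)
=\exp\big(c\,(U(x)-U(y))\big)\,e(y,x)$ for a real constant $c$.
\item[(c)] $\log e(\sigma^kx,y)\to0$ exponentially fast as $k\to+\infty$,
locally uniformly.
\end{itemize}
We define the \textit{hyperelliptic gamma function} by
\begin{equation}\label{Gamma}
\Gamma(x,y):=\prod_{k,l\ge0}
\frac{e(p^{k+1}q^{l+1}sy,\,x)}{e(p^kq^lx,\,sy)} .
\end{equation}
In each variable it is the modulus of a multivalued meromorphic function.
Let $W_k$ be the divisor of fixed points of $\sigma^ks$. Then
$W:=W_0+W_\alpha+W_\beta+W_{\alpha+\beta}$ has degree $4g+4$. Put
\[
\omega(x):=\bigg(\frac{\prod_{w\in W}\Gamma(x,w)}{\Gamma(x,x)}\bigg)^{1/2},
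\qquad
\kappa(x):=\lim_{y\to x}\frac{|dz|}{|z(y)-z(x)|\,\Gamma(y,sx)} .
\]
Both are finite and positive everywhere.

Let $n\ge0$ and $\nu:=2g+2n+2$. For $a\in X^\nu$ write $A:=a_1+\dots+a_\nu$
and $U(A):=\sum U(a_j)$. We call $a$ \textit{balanced}, and write
$a\in\cA_n$, if
\begin{equation}\label{balance}
A\sim(g+n+1)\,\infty\ \text{ on }H,\qquad
U(A)=\tfrac12(g+1)(\alpha+\beta).
\end{equation}
Here $\sim$ is linear equivalence; points of $X$ also denote their images
in quotients of $X$. With $x^\pm$ indicating a product over $x$ and $sx$, put
\begin{align*}
\Lambda(a,x)&:=\prod_{1\le i<j\le n}\frac1{\Gamma(x_i^\pm,x_j^\pm)}
\prod_{i=1}^n\frac{\prod_{j=1}^\nu\Gamma(a_j,x_i^\pm)}
{\Gamma(x_i,x_i)\,\Gamma(sx_i,sx_i)}\,\frac{\kappa(x_i)}{\omega(x_i^\pm)},\\
\Pi(a)&:=\prod_{1\le i<j\le\nu}\Gamma(a_i,a_j)\prod_{j=1}^\nu\frac1{\omega(a_j)} .
\end{align*}

The last ingredient is invisible in genus one. Consider the compact curves
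\[
X_p:=X/\langle p\rangle,\qquad Y_p:=X_p/\langle s\rangle,\qquad
Z_p:=X_p/\langle qs\rangle .
\]
The divisor $F_p$ of fixed points of $s$ on $X_p$ has degree $2g+2$, and
$Y_p$, $Z_p$ have genus $g_p=\frac12(\alpha-1)(g-1)$. By
Lemma~\ref{lem:bundles}, each $a\in\cA_n$ determines unique line bundles
$L_p$ on $Y_p$ and $M_p$ on $Z_p$ such that
\begin{equation}\label{LM}
\widetilde L_p-\widetilde M_p\sim A-F_p,\qquad
\deg L_p=g_p-1+n,\qquad \deg M_p=g_p-1,
\end{equation}
where the tilde denotes pullback to $X_p$. Interchanging $p$ and $q$ defines
$L_q$ and $M_q$. A line bundle of degree one less than the genus, on a curve
with period matrix $\Omega$, corresponds under Riemann's identification to a
point $w$ of the Jacobian. Its theta norm \cite{Fa84} is
\[
\Th:=(\det\im\Omega)^{1/4}
\exp\big(-\pi\im w^{T}(\im\Omega)^{-1}\im w\big)\,|\Theta(w;\Omega)| .
\]
This number is independent of all choices, is invariant under Serre duality,
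and vanishes exactly when the bundle has a nonzero section. In genus zero it
is $1$.

We say that a cycle $\cC$ \textit{separates} $a$ if it is the boundary of a
region which has the end $U\to+\infty$ and all points $p^kq^la_j$
($k,l\ge0$) inside, and the other end and all points $sp^kq^la_j$ outside.
If all $U(a_j)>0$, one can take $\cC=\{U=0\}$.

\begin{theorem}[Hyperelliptic beta integral]\label{thm:main}
Let $a\in\cA_n$, and let $\cC$ separate $a$. There is a meromorphic $n$-form
$\Delta$ on $X^n$, unique up to a constant of modulus one, such that
\begin{equation}\label{integrand}
|\Delta(x)|=\Th\Big(L_p-\sum_{i=1}^nx_i\Big)\,
\Th\Big(L_q-\sum_{i=1}^nx_i\Big)\,\Lambda(a,x).
\end{equation}
It satisfies
\begin{equation}\label{main}
\frac1{(4\pi)^n\,n!}\,\bigg|\int_{\cC^n}\Delta\bigg|
=\Th(M_p)\,\Th(M_q)\,\Pi(a).
\end{equation}
\end{theorem}

Absolute values spare us the choice of homology bases and of branches, and
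they lose no information. The quotient $\int\Delta\big/\Delta(x)$ is
meromorphic in $(a,x)$ on a connected space. Hence \eqref{main} determines
it up to one constant phase, which is fixed by the residue
relation~\eqref{residue} below.

Let us show how \eqref{main} reduces to \eqref{ellbeta}. For $g=1$ we have
$X=\C^\times$, $sx=1/x$ and $\sigma x=rx$ with $|r|<1$. Then
\begin{gather*}
e(x,y)=|1-x/y|,\qquad \Gamma(x,y)=|\Gamma_{p,q}(xy)|,\\
\kappa(x)=|(p;p)_\infty(q;q)_\infty\,dx/x|,
\end{gather*}
and $\omega=1$ by the duplication formula. The theta factors are $1$, and
\eqref{balance} says that $\prod a_j=pq$. For positive parameters both sides
of \eqref{ellbeta} are positive, so we obtain \eqref{ellbeta} for
$(p,q)=(r^\alpha,r^\beta)$ with $0<r<1$. These pairs are dense in $(0,1)^2$,
and \eqref{ellbeta} follows in general by continuity and analytic
continuation. The basic and ordinary beta integrals are its well-known
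limits.

For $g\ge2$ the curve $H$ and the covering are arbitrary, but $\alpha$ and
$\beta$ remain discrete parameters. In a construction of this kind that
cannot be avoided, since $q$ acts on $X_p$, whose automorphism group is
finite. We do not obtain an integral for curves that are not hyperelliptic.

Several ideas in the proof come from earlier work. First-order difference
equations in the parameters were used in \cite{Sp01,Sp07}, determinants of
single integrals in \cite{Ra10,RS09}, and sheaves on a curve with two
involutions in \cite{Ra13}. The curves $Y_p$ and $Z_p$ occur in Ries'
description \cite{Ri83} of the Prym variety of $X_p\to H$. In the elliptic
case one can conclude by a density argument for the shifts of the
parameters. Here the orbits of the shifts are discrete, and we use instead a
curvature identity and the compactness of a linear system.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In
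Section~\ref{sec:FT} we extend the addition formula and the
summation~\eqref{FT}.

\section{Proof of Theorem~\ref{thm:main} by moving the parameters in a
linear system}\label{sec:proof}

Statements about $p$ have counterparts with $p$ and $q$ interchanged, which
we use without comment. A \textit{general} point lies outside a countable
union of proper analytic subsets. We need two standard facts.
\begin{itemize}
\item[(F1)] Consider a holomorphic family of line bundles of degree one less
than the genus. If a square holomorphic matrix computes their cohomology,
then its determinant equals the theta function of the family up to a nowhere
vanishing factor \cite[Chapter~IV]{ACGH}.
\item[(F2)] On a normal complex space, a plurisubharmonic function extends
across a nowhere dense analytic set near which it is locally bounded above.
It extends across any analytic set of codimension at least two \cite{GR56}.
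\end{itemize}

\subsection{General arguments}

\begin{lemma}\label{lem:harm}
Let $N\ge1$. A harmonic function on $X$ that is annihilated by a power of
$f\mapsto f\circ\sigma^N-f$ is a linear combination of $1$ and $U$.
\end{lemma}

\begin{proof}
By induction we may assume $f\circ\sigma^N-f=c_1U+c_0$. A harmonic function
has the same flux through all level curves of $U$. So the left-hand side has
flux zero, whereas $U$ has positive flux. Thus $c_1=0$, and $f-c_0U/N$ is
harmonic on the compact surface $X/\langle\sigma^N\rangle$.
\end{proof}

\begin{lemma}\label{lem:e}
There is a function $e$ with the properties \textup{(a)--(c)}.
\end{lemma}

\begin{proof}
Consider the Laplacian on functions with $f\circ\sigma=\zeta f$. Writing
$f=\zeta^Uf_0$ turns it into a family of elliptic operators of index zero on
$H$, holomorphic in $\log\zeta$. By the maximum principle it is invertible
for $|\zeta|=1$, $\zeta\ne1$. Let $G_\zeta(x,y)$ be its Green function, with
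singularity $\log|z(x)-z(y)|$. By the analytic Fredholm theorem $G_\zeta$ is
meromorphic in $\zeta$ near the unit circle, with no pole except $\zeta=1$.
We have $G_\zeta(\sigma x,y)=\zeta G_\zeta(x,y)$ and
\[
G_\zeta(x,y)=G_\zeta(\sigma x,\sigma y)=G_{1/\zeta}(y,x)=G_{1/\zeta}(sx,sy).
\]
Define $\log e$ as the mean of $G_\zeta$ over a circle
$|\zeta|=1-\varepsilon$. It is real, and everything is clear except the last
equality in (b). The difference $\log e(y,x)-\log e(x,y)$ is the residue of
$G_\zeta/\zeta$ at $1$. In each variable it is harmonic on all of $X$ and
satisfies the hypothesis of Lemma~\ref{lem:harm}. Being antisymmetric, it is
a multiple of $U(x)-U(y)$.
\end{proof}

Put $\tau:=\sigma^{(\alpha+\beta)/2}s$ and
$\vartheta_p(x,y):=\prod_{k\ge0}e(p^kx,y)\,e(p^{k+1}y,x)$. From (b) and
\eqref{Gamma} we get
\begin{gather}
\Gamma(x,y)=\Gamma(y,x)=\Gamma(\sigma x,\sigma^{-1}y)
=\Gamma(\tau x,\tau y)^{-1},\label{Gsym}\\
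\Gamma(qx,y)=\vartheta_p(x,sy)\,\Gamma(x,y).\label{Gshift}
\end{gather}
Again by (b),
\begin{equation}\label{Green}
G_p(x,y):=\log\vartheta_p(x,y)+\frac{c}{2\alpha}\,w(w-\alpha),
\qquad w=U(x)-U(y),
\end{equation}
is a symmetric function on $X_p\times X_p$.

We say that a non-negative function has order $m$ at a point if it is
$|z|^m$ times a positive continuous function there. In this sense
$x\mapsto\Gamma(sx,y)$ has divisor $\gamma y$, where
\[
\gamma=\sum_{k\in\Z}\gamma_k\sigma^k
:=\sum_{k,l\ge1}p^{-k}q^{-l}-\sum_{k,l\ge0}p^kq^l,
\qquad (q-1)\gamma=\sum_{k\in\Z}p^k .
\]
Choose integers with $\alpha\bar\alpha+\beta\bar\beta=1$. The solutions of
$k=\alpha i+\beta j$ are $(i,j)=(\bar\alpha k+\beta l,\bar\beta k-\alpha l)$,
$l\in\Z$. Counting them gives
\begin{equation}\label{floor}
-\gamma_k=\lfloor\bar\beta k/\alpha\rfloor+\lfloor\bar\alpha k/\beta\rfloor+1,
\qquad -\gamma_k-\gamma_{-k}=1_{\alpha|k}+1_{\beta|k}.
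\end{equation}
The function $\Gamma(x,x)$ has divisor $\sum\gamma_{-k}W_k$. So has
$\prod_{w\in W}\Gamma(x,w)$, because $\sigma W_k=W_{k+2}$ and $\gamma$ equals
$(1+p)(1+q)$ times the same series in $p^2,q^2$. Hence $\omega$ is finite and
positive. Since $\tau W=W$, we also have $\omega(\tau x)=1/\omega(x)$.

For $a\in\cA_n$ let
\[
\Phi=P(u)+Q(u)\,v,\qquad \deg P\le g+n+1,\quad\deg Q\le n,
\]
be the function on $H$ with divisor $A-(g+n+1)\infty$. Up to a scalar it is a
point of $\PP^d$, where $d=g+2n+2$. For $m\in\Z^\nu$ write $|m|:=\sum m_j$ and
$\sigma^ma:=(\sigma^{m_j}a_j)_j$.

\begin{lemma}\label{lem:A}
The space $\cA_n$ is normal and irreducible. Its quotient by the permutations
and the shifts $\sigma^r$ with $|r|=0$ is $\PP^d$.
\end{lemma}

\begin{proof}
The first condition in \eqref{balance} defines a covering space of a fibre of
the Abel map on $H^\nu$. This fibre is cut out by $g$ equations and is finite
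over $\PP^d$. It is smooth wherever the $u(a_j)$ take at least $g$ values,
hence outside a set of dimension at most $g-1$. So it is a normal local
complete intersection.

Each component of the covering space maps onto $\PP^d$, and so contains a
point with $Q=0$. At such a point the indices split into pairs $\{i,j\}$ with
$a_j=\sigma^ksa_i$, and $U(A)$ is the sum of the labels $k$. By Abel's theorem
$U(A)$ is locally constant, so it is always an integer. This gives the second
assertion.

For a fixed labelled pairing these points form the connected set $X^{\nu/2}$.
Suppose that $\{1,2\}$ and $\{3,4\}$ have labels $k$ and $k'$. When
$a_3=\sigma^la_1$, the pairs $\{3,2\}$ and $\{1,4\}$ have labels $k+l$ and
$k'-l$. Such moves connect all labelled pairings with a given sum. Thus
$\cA_n$ is connected.
\end{proof}

\subsection{Construction of the integrand}

Regard $\rho:=\Phi/(\Phi\circ\iota)$ as a function on $X$. Its divisor is
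$\sum_k\sigma^k(A-sA)$. Define divisors on $X$ by
\begin{align*}
\fd_p&:=-(1+s)\sum_k\big(\lfloor\bar\beta k/\alpha\rfloor+1\big)\sigma^kA
+l_p\,\infty,\\
\fd_q&:=-(1+s)\sum_k\lfloor\bar\alpha k/\beta\rfloor\,\sigma^kA+l_q\,\infty,
\end{align*}
where $2l_p=\nu-(g+1)(\bar\beta-\bar\alpha)-g+1$ and $l_q=1-g-l_p$. These are
integers because $\bar\beta-\bar\alpha$ is odd. By \eqref{floor},
\begin{equation}\label{dsum}
\fd_p+\fd_q+\dv(du/v)=(1+s)\gamma A .
\end{equation}
Moreover $p^{-1}\fd_p=\fd_p-\bar\beta\dv\rho$ and
$q^{-1}\fd_q=\fd_q-\bar\alpha\dv\rho$. Hence the meromorphic functions $f$ with
\[
f\circ p=\rho^{-\bar\beta}f,\qquad \dv f\ge\fd_p,
\]
are the local sections of a line bundle $\cN_p$ on $X_p$. It depends
holomorphically on $a$. In the same way $\bar\alpha$ and $\fd_q$ define
$\cN_q$.

\begin{lemma}\label{lem:bundles}
There is exactly one pair $(L_p,M_p)$ satisfying \eqref{LM}. The sections of
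$L_p$ are the sections $f$ of $\cN_p$ with $f\circ s=-f$. The sections of
$M_p$ are the sections $h$ of $\cN_p(-A)$ with
$\rho^{\bar\alpha}\cdot(h\circ qs)=h$.
\end{lemma}

\begin{proof}
Write $t:=qs$. Let $f$ be a meromorphic section of $\cN_p$. By the argument
principle, the degree of $\dv f$ in the strip $\lambda<U\le\lambda+\alpha$ is
$\pm\bar\beta$ times the winding number of $\rho$ along $U=\lambda$. The mean
of this winding number over $\lambda\in[0,1]$ is proportional to
$\int_HdU\wedge d\arg\rho$. This vanishes by Stokes' theorem, since $dU$ is
harmonic. The mean degree of $\fd_p$ in the strip is
$2\bar\beta U(A)-\nu(\alpha+1)+2\alpha l_p$. With \eqref{balance} we obtain
\[
\deg\cN_p=\alpha(g-1)+g+1+2n .
\]
For $\fd_q$ the mean degree is $2\bar\alpha U(A)+\nu(\beta-1)+2\beta l_q$,
which gives the corresponding formula for $\cN_q$.

Clearly $f\mapsto f\circ s$ is an involution of $\cN_p$. Adding $\sum_kp^kA$
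to \eqref{dsum} gives $(s+q)\gamma A$, which is $t$-invariant. Also
$t\fd_q=\fd_q+\bar\alpha\dv\rho$. Therefore
$h\mapsto\rho^{\bar\alpha}\cdot(h\circ t)$ is an involution of $\cN_p(-A)$.
For general $a$ we have $\rho=1$ at all Weierstrass points, so both
involutions act trivially on the fibres over their fixed points. By
continuity this holds for all $a$. The sections in the statement thus form
line bundles with $\widetilde L_p=\cN_p(-F_p)$ and
$\widetilde M_p=\cN_p(-A)$. This gives \eqref{LM}.

For uniqueness, let two bundles of degree zero on $Y_p$ and $Z_p$ have the
same pullback. On it $s$ and $t$ act as involutions, trivially over their
fixed points, and $(ts)^\alpha$ acts as a scalar. As $\alpha$ is odd,
$(ts)^\alpha s$ is conjugate to $t$, so the scalar is $1$. The bundle then
descends to $X_p/\langle s,t\rangle=\PP^1$, and both original bundles are
trivial.
\end{proof}

For $m\in\Z^\nu$ put $E_m:=\sum_j\frac{q^{m_j}-1}{q-1}\,a_j$, a divisor of
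degree $|m|$, and
\[
L_p(m):=L_p(-E_m),\qquad M_p(m):=M_p(-qE_m).
\]
Their sections are described as in Lemma~\ref{lem:bundles}, with $\cN_p$
replaced by $\cN_p(-E_m-sE_m)$ and $A$ by $\sum q^{m_j}a_j$.

If $|r|=0$, then $L_p(r),M_p(r),L_q,M_q$ are the bundles belonging to $q^ra$.
Indeed, the divisors $\fd_p,\fd_q$ of $q^ra$ differ from those just used by
opposite divisors of a rational function of $u$. Moving such a function from
a section $f$ of $\cN_p$ to a section $f'$ of $\cN_q$ does not change the form
$ff'\,du/v$.

\begin{lemma}\label{lem:D}
The operator $Dh:=h-h\circ s$ maps sections of $M_p(m)$ to sections of
$L_p(m)$, and it is injective if $Q\ne0$. If $\cC$ separates $q^mp^{m'}a$,
then
\begin{equation}\label{vanish}
\int_\cC(Dh)\,f'\,\frac{du}v=0\qquad\text{for}\quad
h\in H^0(M_p(m)),\ f'\in H^0(L_q(m')).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is clear. If $Dh=0$, then $h\circ q=\rho^{\bar\alpha}h$ and
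$h\circ p=\rho^{-\bar\beta}h$. Since $q^\alpha=p^\beta$, this gives
$\rho h=h$, so $h=0$ if $Q\neq0$.

Let $b:=q^mp^{m'}a$ and $\eta:=hf'\,du/v$. Then $(qs)^*\eta=\eta$, and the
integrand in \eqref{vanish} is $\eta-s^*\eta$. By \eqref{dsum} and
$(p-1)(q-1)\gamma=0$ we have $\dv\eta\ge(s+q)\gamma\sum b_j$. So the poles of
$\eta$ lie in $qS\cup sS$, where $S=\{p^kq^lb_j:k,l\ge0\}$. Let $\cC$ bound
the region $\mathcal D$. Each of $\mathcal D$, $X\setminus s\mathcal D$ and
$X\setminus qs\mathcal D$ contains $qS$ and the end $U\to+\infty$, and omits
$sS$ and the other end. By Cauchy's theorem,
$\int_\cC\eta=-\int_\cC s^*\eta=-\int_\cC(qs)^*\eta$. Hence all three
integrals vanish.
\end{proof}

\begin{lemma}\label{lem:nonvan}
For general $a\in\cA_n$ we have $h^0(M_p)=0$ and $h^0(L_p)=n$.
\end{lemma}

\begin{proof}
The shifts $q^r$ with $|r|=0$ are automorphisms of the irreducible space
$\cA_n$. So for general $a$ the number $h^i(M_p(m))$ depends only on $k=|m|$.
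Call it $h^i(k)$.

Suppose $h^0(k+1)=h^0(k)$. Then, for $|m|=k$, the space $H^0(M_p(m))$ is
unchanged when we raise $m_1$ by one, and also when we raise $m_2$ by one.
These two vanishing conditions are at different points, so the space is
unchanged when we raise both. Hence $h^0(k+2)=h^0(k)$. Continuing, and since
the degree tends to $-\infty$, we get $h^0(k)=0$. By Serre duality,
$h^1(k-1)=h^1(k)$ likewise implies $h^1(k)=0$.

By Riemann--Roch, either $h^0(-1)=h^0(0)$ or $h^1(-1)=h^1(0)$. Therefore
$h^0(0)=h^1(0)=0$. Finally, $D$ is an injection between the direct images of
$M_p$ and $L_p$ on $\PP^1$, which both have rank $\alpha$. Its cokernel is
torsion, so $h^1(L_p)=0$.
\end{proof}

\subsection{A curvature identity}

Using local coordinates for the $x_i$, define
\[
\Psi(a,x):=\log\frac{\Th(M_p)\,\Th(M_q)\,\Pi(a)}
{\Th(L_p-\sum x_i)\,\Th(L_q-\sum x_i)\,\Lambda(a,x)} .
\]
Extend $\log\Gamma$ bilinearly to divisors. The definitions of $\Pi$ and
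$\Lambda$ amount to
\begin{equation}\label{BB}
\log\frac\Pi\Lambda=\frac12\log\Gamma(B,B),\qquad
B:=A-\frac12W-\sum_{i=1}^n(x_i+sx_i).
\end{equation}
Here $\Gamma(x_i,sx_i)$ is read as $1/\kappa(x_i)$, and the constant terms
involving only $W$ are omitted. Observe that $\deg B=0$ and, by
\eqref{balance}, that $U(B)=0$.

\begin{lemma}\label{lem:curv}
$\Psi$ is pluriharmonic outside a proper analytic subset of
$\cA_n\times X^n$.
\end{lemma}

\begin{proof}
We compute the Levi form on a tangent vector. The corresponding variation
$\xi$ of $B$ is a linear functional on holomorphic $1$-forms on $X$. By Abel's
theorem it annihilates the forms coming from $H$, and in particular
$\partial U$.

On the tangent space of the Jacobian of $X_p$ use the Hermitian product
\[
(\xi,\eta)_p:=\tfrac\pi2\,\xi^T(\im\Omega)^{-1}\bar\eta ,
\]
which is invariant under automorphisms. With this normalization, on any
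curve, $\log\Th$ has Levi form $-|\xi|^2$. Off the diagonal, the Laplacian of
$G_p(x,y)$ in $x$ does not depend on $y$. So, up to a function of $x$ plus a
function of $y$, $G_p$ equals
$\log|E(x,y)|-\pi\im w^T(\im\Omega)^{-1}\im w$, where $E$ is the prime form
and $w$ is the Abel image of $x-y$. Hence $\partial_x\bar\partial_yG_p$ is the
product $(\,\cdot\,,\cdot\,)_p$.

Let $K:=\partial_x\bar\partial_y\log\Gamma(x,y)$. By (a) it extends smoothly
to $X\times X$ and is holomorphic in $x$. The Levi form of \eqref{BB} is
$K(\xi,\xi)$. By \eqref{Gshift} and \eqref{Green},
\[
K(q\eta-\eta,\xi)=(\eta,s\xi)_p,\qquad K(p\eta-\eta,\xi)=(\eta,s\xi)_q
\]
for all tangent vectors $\eta$ to $X$. On $X_p$ the vectors $\xi$ and $s\xi$
are orthogonal to the $\sigma$-invariant vectors. On that orthogonal
complement $J_p:=(q-1)^{-1}$ exists, and we extend it by zero. The holomorphic
$1$-form
\[
\eta\mapsto K(\eta,\xi)-(J_p\eta,s\xi)_p-(J_q\eta,s\xi)_q
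\]
is invariant under $p$ and $q$. So it comes from $H$ and is annihilated by
$\xi$. Thus
\begin{equation}\label{K}
K(\xi,\xi)=(J_p\xi,s\xi)_p+(J_q\xi,s\xi)_q .
\end{equation}

Now work on $X_p$ and drop the index. Let $\lambda$ and $\mu$ be the
variations of the pullbacks of $L_p-\sum x_i$ and $M_p$. Then
$s\lambda=\lambda$, $qs\mu=\mu$, and $\xi=\lambda-\mu$ by \eqref{LM}. Both
$\lambda$ and $\mu$ lie in the orthogonal complement above, where
\[
sJs=(qs)J(qs)=-qJ=-1-J .
\]
It follows that $(J\lambda,\lambda)=-\frac12|\lambda|^2$ and
$(qJ\mu,\mu)=\frac12|\mu|^2$. It also follows that $J\mu$ is odd under $s$ and
that $qJ\lambda$ is odd under $qs$. Therefore
\[
(J\xi,s\xi)=(J\lambda-J\mu,\ \lambda-q^{-1}\mu)
=-\tfrac12|\lambda|^2+\tfrac12|\mu|^2 .
\]
Pullback under a double covering doubles the Hermitian product. So the last
expression is the Levi form of $\log\Th(L_p-\sum x_i)-\log\Th(M_p)$. Together
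with \eqref{K} this proves the lemma.
\end{proof}

\subsection{Proof of \eqref{integrand} and \eqref{main}}

Let $a$ be general. Choose bases $f_1,\dots,f_n$ of $H^0(L_p)$ and
$f'_1,\dots,f'_n$ of $H^0(L_q)$, and put
\[
\Delta_a(x):=\det\big(f_i(x_j)\big)\det\big(f'_i(x_j)\big)
\prod_{j=1}^n\frac{du}v(x_j),\qquad
I(a):=\det\Big(\int_\cC f_if'_j\frac{du}v\Big).
\]
Expanding the determinants gives $\int_{\cC^n}\Delta_a=n!\,I(a)$. The function
\[
\Xi_n:=\log|I(a)/\Delta_a(x)|-\Psi(a,x)
\]
does not depend on the bases and is symmetric in the $a_j$. For $n=0$ we set
$I=\Delta_a=1$. We shall prove that $\Xi_n=n\log4\pi$.

\smallskip\noindent\textit{Step 1: $\Delta_a$ is a multiple of $\Delta$.}
Compare the divisors in $x_1$ of $\Delta_a$ and of the right-hand side of
\eqref{integrand}. By \eqref{dsum} and Lemma~\ref{lem:bundles}, the first is
$(1+s)\gamma A$ plus the pullbacks of
\begin{itemize}
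\item $F_p$ and $F_q$,
\item the divisor $\sum_{j>1}x_j$ on $Y_p$ and on $Y_q$,
\item the zero divisors of the two theta factors.
\end{itemize}
By \eqref{floor}, the first item is the divisor of
$\Gamma(x_1,x_1)^{-1}\Gamma(sx_1,sx_1)^{-1}$, and the second is that of
$\prod_{j>1}\Gamma(x_1^\pm,x_j^\pm)^{-1}$. So the two divisors agree.

By Lemma~\ref{lem:curv}, the logarithm of the quotient of the moduli is then
harmonic in $x_1$ on all of $X$. It is $s$-invariant. It is also annihilated
by a power of $\sigma^{\alpha\beta}-1$, by \eqref{Gsym}--\eqref{Green} and the
definition of $\cN_p,\cN_q$. By Lemma~\ref{lem:harm} it is constant. The same
holds in each $x_i$. This proves \eqref{integrand} for general $a$, and shows
that $\Xi_n$ does not depend on $x$.

\smallskip\noindent\textit{Step 2: a residue relation.}
Let $n\ge1$. Fix general $a^-\in\cA_{n-1}$ and $y\in X$, and let $a$ tend to
$(a^-,sy,y)\in\cA_n$. At the limit point, $M_p$ is the bundle of $a^-$, and
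$L_p$ is the bundle of $a^-$ twisted by $y$. As before, a factor $u-u(y)$
merely moves between $f$ and $f'$.

By Lemma~\ref{lem:nonvan} we can choose the bases holomorphically near the
limit point so that $f_i$ and $f'_i$, as sections of $L_p$ and $L_q$, vanish at
$a_\nu$ exactly for $i<n$. In the limit those with $i<n$ form bases for $a^-$.

The contour is pinched only at $y$ and $sy$. Move it across $a_\nu$ and
$sa_\nu$. Only the form $f_nf'_n\,du/v$ has poles there, and its two residues
are opposite because it is odd under $s$. These residues tend to infinity,
while the remaining integrals converge. With $x^-:=(x_1,\dots,x_{n-1})$ we get
\begin{equation}\label{residue}
\frac{I(a)}{\operatorname{Res}_{x_n=a_\nu}\Delta_a(x)}
\longrightarrow4\pi i\,\frac{I(a^-)}{\Delta_{a^-}(x^-)} .
\end{equation}
By induction on $n$, $I$ does not vanish identically. Hence $\Xi_n$ is
pluriharmonic outside a proper analytic subset.

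As $x_n\to a_\nu$ we have
$\Gamma(a_\nu,sx_n)\kappa(x_n)\sim|dz|/|z(x_n)-z(a_\nu)|$. So the coefficient
of this singularity in $\Lambda(a,x)$ is asymptotic, in our limit, to
\[
\Lambda(a^-,x^-)\,\Gamma(a_{\nu-1},a_\nu)\,
\frac{\prod_{j\le\nu-2}\Gamma(a_j,y^\pm)}{\omega(y^\pm)}
\sim\Lambda(a^-,x^-)\,\frac{\Pi(a)}{\Pi(a^-)} .
\]
The theta factors tend to those of $(a^-,x^-)$. Consequently
\begin{equation}\label{rec}
\Xi_n(a)\longrightarrow\Xi_{n-1}(a^-)+\log4\pi .
\end{equation}

\smallskip\noindent\textit{Step 3: a determinant formula.}
We work near an arbitrary point of $\cA_n$ with $Q\ne0$, and fix general $x$.
The sign $\asymp$ means that the quotient is bounded above and below there.

Take $m\le0$ with $|m|$ so negative that $L_p(m)$ and $M_p(m)$ have no first
cohomology. Then $V:=H^0(L_p(m))$ and $V':=H^0(M_p(m))$ form holomorphic
vector bundles, and $D$ embeds $V'$ in $V$ with corank $n$. Complete a frame
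of $DV'$ to a frame of $V$ by holomorphic sections
$\hat f_1,\dots,\hat f_n$. Let $\delta_p$ be the determinant of the map
$M_p(m)/M_p\to L_p(m)/L_p$ induced by $D$. We claim that
\begin{equation}\label{delta}
|\delta_p|\asymp\Pi(a)/\Pi(q^ma).
\end{equation}

Pass from $m$ to $0$ by raising one entry at a time. This makes the map
triangular. Suppose that the current vector is $k$, that $b=q^ka$, and that we
raise $k_j$. The diagonal entry is the value at $b_j$ of the section $Dh$ of
$L_p(k)$, where $h$ generates $M_p(k)$ near $sb_j$. In the twisted bundle
$\cN_p$, the section $h$ vanishes at all the $b_i$, so $Dh(b_j)=-h(sb_j)$.
Away from $F_p$, this vanishes to first order exactly where $sb_j=b_i$ on
$X_p$ with $i\ne j$. Near $F_p$, choose $z$ with $z\circ s=-z$ and write
$h=(z-z(b_j))h_1$. The entry is then the value of $Dh/z$, namely
$2h_1(sb_j)$, and the conclusion is the same. So the modulus of the entry is
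$\asymp\prod_{i\ne j}\vartheta_p(b_j,sb_i)$. By \eqref{Gshift} this proves
\eqref{delta}.

The determinant of the polar part map $DV'\to L_p(m)/L_p$ has modulus
$\asymp|\delta_p|\,\Th(M_p)$, by (F1). So for general $a$ there is a unique
basis of $H^0(L_p)$ with $f_i\equiv\hat f_i$ modulo $DV'$. Next consider the
map $V\to L_p(m)/L_p\oplus\C^n$ given by the polar part and the values at
$x_1,\dots,x_n$. By (F1) its determinant has modulus
$\asymp\Th(L_p-\sum x_j)$. With respect to $DV'$ and the $f_i$ it is block
triangular. Therefore
\begin{equation}\label{det}
\big|\det\big(f_i(x_j)\big)\big|\asymp
\frac{\Th(L_p-\sum x_j)}{|\delta_p|\,\Th(M_p)} .
\end{equation}

\smallskip\noindent\textit{Step 4: invariance under shifts.}
Let $n\ge1$ and $|r|=0$, and take $m\le r$ in Step~3. The same $V$, $V'$ and
$\hat f_i$ serve for $q^ra$. They give a basis $f^r_i$ of $H^0(L_p(r))$ with
$f^r_i\equiv f_i$ modulo $DV'$. With these bases and the same $f'_j$,
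\eqref{vanish} gives $I(q^ra)=I(a)$. Hence
\begin{equation}\label{diff}
\Xi_n(q^ra)-\Xi_n(a)
=\log\bigg|\frac{\det(f_i(x_j))}{\det(f^r_i(x_j))}\bigg|
-\Psi(q^ra,x)+\Psi(a,x).
\end{equation}
By \eqref{delta} and \eqref{det}, applied to $a$ and to $q^ra$, this is
locally bounded on $\{Q\ne0\}$. The complement of that set has codimension
$n+1\ge2$.

Furthermore, \eqref{diff} depends only on the images of the $a_j$ in $X_p$.
For the determinants and theta factors this holds because those images
determine $L_p$, $M_p$ and, up to a scalar, $D$. For the gamma factors, the
shift replaces $B$ by $B_r=B+(q-1)E_r$. By \eqref{Gshift} it changes
\eqref{BB} by
\[
\tfrac12\log\vartheta_p\big(E_r,\,s(B+B_r)\big)
=\tfrac12G_p\big(E_r,\,s(B+B_r)\big).
\]
The equality holds because both divisors have degree zero and $U(B+B_r)=0$.

So \eqref{diff} descends to the quotient of $\cA_n$ by the shifts $p^{r'}$
with $|r'|=0$. This space is compact, normal and irreducible. By (F2) and the
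maximum principle, \eqref{diff} is a constant. The constant is additive in $r$
and invariant under permutations of $r$, hence zero. The same argument applies
to $p^r$. Since $\alpha$ and $\beta$ are coprime, $\Xi_n$ is invariant under
all $\sigma^r$ with $|r|=0$. By Lemma~\ref{lem:A} it descends to $\PP^d$.

\smallskip\noindent\textit{Step 5: $\Xi_n$ is constant for $n\ge1$.}
Call a pair $i\le j$ \textit{resonant} if $a_i=\sigma^ksa_j$ for some $k$.
Regard $P,Q,R$ as binary forms. A resonance with $i<j$ requires a common zero
of $P$ and $Q$, and one with $i=j$ a common zero of $P$ and $R$. These are
distinct hypersurfaces in $\PP^d$, and a general point of any of their
components has just one resonant pair. So outside a set of codimension two we
have $Q\ne0$ and at most one resonant pair.

Lift such a point to $\cA_n$. Using a shift, we may assume that a resonant
pair has $k=1$ if $i<j$, and $k\in\{1,2\}$ if $i=j$. Since $\gamma_{-1}=0$,
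the factor $\Pi$ is finite and nonzero near this lift.

Apply Step~3 for $p$ and for $q$, with vectors $m$ and $m'$ supported at an
index that belongs to no resonant pair. Then one cycle $\cC$ separates
$q^mp^{m'}a$ for all nearby $a$. By \eqref{vanish},
$I(a)=\det\big(\int_\cC\hat f_i\hat f'_j\,du/v\big)$, which is holomorphic
there. By \eqref{det},
\[
\exp\Xi_n\asymp|\delta_p\,\delta_q\,I(a)| .
\]
So $\Xi_n$ is locally bounded above outside a set of codimension two. By (F2)
it extends to a plurisubharmonic function on $\PP^d$, and is therefore
constant.

\smallskip\noindent\textit{Step 6: the constant.}
By \eqref{rec}, $\Xi_0$ is constant too, and $\Xi_n=\Xi_0+n\log4\pi$. The
involution $\tau$ preserves $\cA_0$, and $\Pi(\tau a)=1/\Pi(a)$ by
\eqref{Gsym}. Since $\tau s\tau=pqs$, it interchanges $Y_p$ and $Z_p$. The
canonical classes satisfy
$\widetilde K_{Y_p}+F_p\sim\widetilde K_{Z_p}+\tau F_p$. So by \eqref{LM} and
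uniqueness, the bundles of $\tau a$ are $K_{Y_p}-\tau M_p$ and
$K_{Z_p}-\tau L_p$. It follows that $\Xi_0(\tau a)=-\Xi_0(a)$, and hence
$\Xi_0=0$.

This proves the theorem for general $a$. Any $a$ separated by $\cC$ is a limit
of general points separated by $\cC$. Away from the poles, the right-hand sides
of \eqref{integrand} converge locally uniformly. By Montel's theorem a
subsequence of the forms $\Delta$ converges there. The limit satisfies
\eqref{integrand}, so it is meromorphic, and it satisfies \eqref{main}.
\qed

\section{Hyperelliptic extensions of the Frenkel--Turaev summation}
\label{sec:FT}

Terminating identities need no gamma function. They can be written without
absolute values, and they hold on any curve with two involutions.

\subsection{An extension of the addition formula}

Let $L$ be a line bundle without nonzero sections, of degree one less than
the genus, on a compact Riemann surface. Its Szeg\H{o} kernel $S_L(y,y')$ is
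the unique section of $L$ in $y$, and of $K\otimes L^{-1}$ in $y'$, whose only
pole is $dz(y')/(z(y)-z(y'))$. Let $E$ be the prime form, with
$E(y,y')\approx z(y)-z(y')$, and put
\[
\{x_1,\dots,x_n\,|\,y_1,\dots,y_n\}_L:=
\frac{\Theta(L+\sum y_j-\sum x_i)}{\Theta(L)}\,
\frac{\prod_{i<j}E(x_i,x_j)E(y_j,y_i)}{\prod_{i,j}E(x_i,y_j)} .
\]
Fay's identity \cite[Corollary~2.19]{Fay} states that this product equals
$\det\big(S_L(x_i,y_j)\big)$.

Now let $C$ be any compact Riemann surface with involutions $s$ and $t$. Put
$q:=ts$, $Y:=C/\langle s\rangle$ and $Z:=C/\langle t\rangle$, and let $F$ be
the divisor of fixed points of $s$. Let $L$ on $Y$ and $M$ on $Z$ be bundles
as above, and assume that
\[
\widetilde L-\widetilde M\sim A-F
\]
for an effective divisor $A$. Let $\varphi$ be a meromorphic section of
$\widetilde L\otimes\widetilde M^{-1}$ with divisor $A-F$. Put
$\psi:=\varphi\,dz_Y/dz_Z$, where $z_Y$ and $z_Z$ are local coordinates on $Y$
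and $Z$.

By Lemmas~\ref{lem:bundles} and~\ref{lem:nonvan}, every hyperelliptic curve
provides such data: take $C=X_p$, $t=qs$, and a general point of $\cA_0$. Then
$A$ consists of $2g+2$ points subject to $g$ balancing conditions.

\begin{theorem}\label{thm:trans}
For general points $x_1,\dots,x_n,y_1,\dots,y_n$ of $C$,
\begin{multline}\label{trans}
\sum_{\xi_i\in\{x_i,sx_i\}}\ \prod_{i=1}^n\varphi(\xi_i)\;
\{\xi_1,\dots,\xi_n\,|\,y_1,\dots,y_n\}_M\\
=\sum_{\eta_j\in\{y_j,ty_j\}}\ \prod_{j=1}^n\psi(\eta_j)\;
\{x_1,\dots,x_n\,|\,\eta_1,\dots,\eta_n\}_L .
\end{multline}
\end{theorem}

\begin{proof}
For $n=1$ the claim is
\begin{equation}\label{four}
\varphi(x)S_M(x,y)+\varphi(sx)S_M(sx,y)=\psi(y)S_L(x,y)+\psi(ty)S_L(x,ty).
\end{equation}
For fixed $y$, both sides are meromorphic sections of $L$ in $x$. On the left
the poles at $F$ cancel, since they are at most simple and the sum is
$s$-invariant. So both sides have poles only at the images of $y$ and $ty$ in
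$Y$. Their polar parts agree by the definition of $\psi$. The difference is a
holomorphic section of $L$, hence zero.

For general $n$, take the determinant of \eqref{four} at the pairs
$(x_i,y_j)$. Expand the left side by rows and the right side by columns, and
apply Fay's identity to each term.
\end{proof}

In genus one, the passage from a Cauchy determinant to a summation, by
specializing the variables to geometric progressions, is due to Kajihara and
Noumi \cite{KN03}; see \cite{KMN16} for the very-well-poised case. We use the
same specialization.

\subsection{The summation}

\begin{corollary}[Hyperelliptic Frenkel--Turaev summation]\label{cor:FT}
Let $x\in C$ be general. Let $a$ be a point of $A$ whose $q$-orbit contains no
fixed point of $s$ or $t$. Then
\begin{multline}\label{hFT}
\sum_{k=0}^n\ \prod_{i=0}^{k-1}\varphi(q^ix)\prod_{i=k}^{n-1}\varphi(sq^ix)\;
\{x,\dots,\widehat{q^kx},\dots,q^nx\,|\,a,q^{-1}a,\dots,q^{1-n}a\}_M\\
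=\prod_{j=1}^n\psi(sq^{-j}a)\;
\{x,qx,\dots,q^{n-1}x\,|\,q^{-1}a,\dots,q^{-n}a\}_L,
\end{multline}
where the hat marks an omitted point.
\end{corollary}

\begin{proof}
In \eqref{trans} take $x_i=q^{i-1}x$ and $y_j=q^{1-j}a$. The points $sx_i$ and
$qx_i$ have the same image in $Z$. So a term on the left vanishes unless
$\xi_i=sx_i$ implies $\xi_{i+1}=sx_{i+1}$. The $n+1$ remaining terms are those
in \eqref{hFT}.

Similarly, $ty_j=sq^{-j}a$ and $q^{-j}a$ have the same image in $Y$. Since
$\psi(a)=0$, a nonzero term on the right has $\eta_1=ty_1$, and then
$\eta_j=ty_j$ for all $j$.
\end{proof}

For $C=X_p$ the points $x,\dots,q^nx$ are distinct when $n<\alpha$, and
$\alpha$ may be arbitrarily large. Every hyperelliptic curve therefore gives
summations of every length.

\begin{remark}
Let us check that \eqref{hFT} extends \eqref{FT}. Take $C=\C^\times/p^\Z$,
$sx=1/x$ and $tx=q/x$, now with an arbitrary $q\in\C^\times$. Let $A$ consist
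of $a=a_1,a_2,a_3,a_4$ with $a_1a_2a_3a_4=q$. The curves $Y$ and $Z$ are
rational, so the Riemann theta functions disappear. In suitable
trivializations, $E(x,y)$ is $x^{-1}\theta(x/y;p)\theta(xy;p)$ on $Y$ and
$x^{-1}\theta(x/y;p)\theta(xy/q;p)$ on $Z$, and
\[
\varphi(x)=\frac{\prod_{j=1}^4\theta(x/a_j;p)}{x\,\theta(x^2;p)},\qquad
\frac{\varphi(x)}{\varphi(sx)}
=-q\prod_{j=1}^4\frac{\theta(x/a_j;p)}{\theta(xa_j;p)} .
\]
After division by its term with $k=0$, the sum in \eqref{hFT} becomes the sum
in \eqref{FT} with
\[
(a,b,c,d,e)\mapsto(x^2/q,\ xq^n/a_1,\ x/a_2,\ x/a_3,\ x/a_4).
\]
This is a general solution of $bcde=a^2q^{n+1}$.
\end{remark}

\end{document}
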